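\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\sH}{{\mathcal H}}
\newcommand{\sG}{{\mathcal G}}
\newcommand{\sF}{{\mathcal F}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\lin}[1]{\langle #1\rangle}

\begin{document}

\title{Faces of polytopes with few vertices and few facets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a convex $d$-polytope with at most $N$ vertices and at most $N$ facets has $O(N^{0.3814(d+1)})$ faces, where the Upper Bound Theorem gives $O(N^{\lfloor d/2\rfloor})$. We also show that every affine section of such a polytope has $O(N^{(d+1)/3})$ vertices, which is optimal when $3$ divides $d+1$. No assumption is made on the coordinates.
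\end{abstract}

\maketitle

\section{\textbf{Introduction}}

\subsection{Polytopes with few vertices and few facets}
Let $f(d,N)$ be the largest number of faces of a convex $d$-polytope with at most $N$ vertices and at most $N$ facets. We keep $d$ fixed and let $N$ grow.

The vertices and the facets are the input and the output of a convex hull computation. So $f(d,N)$ measures what an algorithm may lose by building the whole face lattice. Avis, Bremner and Seidel studied this loss in \cite{ABS}. Finding the order of $f(d,N)$ is the problem on intricate polytopes in Erickson's list \cite{E}, where the case $d=4$ is attributed to Kalai, Perles and Stanley. Joins of polygons (see Example \ref{join}) and McMullen's Upper Bound Theorem \cite{M} give
\begin{equation}\label{known}
f(d,N)=\Omega(N^{\lfloor (d+1)/3\rfloor})\quad\hbox{and}\quad f(d,N)=O(N^{\lfloor d/2\rfloor}).
\end{equation}
An incidence theorem of Edelsbrunner and Sharir \cite{ES} yields $f(4,N)=O(N^{4/3})$; see \cite{E,EKZ}. For $d=5$ the bounds (\ref{known}) agree. For $d\geq6$ we know of no published improvement of the exponent $\lfloor d/2\rfloor$, although that bound uses only one of the two hypotheses.

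Here we lower the coefficient of $d$ in the exponent from $1/2$ to less than $0.3814$ (see Theorem \ref{main}). For the vertices of a section we reach the optimal coefficient $1/3$ (see Theorem \ref{sections}). We do not determine the order of $f(d,N)$ itself.

\subsection{Cones, quotients and profiles}
We work with cones. Throughout, $C$ is a pointed polyhedral cone with nonempty interior in a finite-dimensional real vector space $V$. We fix an integer $N\geq2$ such that $C$ has at most $N$ extreme rays, which we simply call rays. A $d$-polytope $P$ corresponds to the cone over $P\times\{1\}$ in $\R^{d+1}$.

Let $\sH\subset V^*$ consist of one defining linear form for each facet of $C$, nonnegative on $C$. For a face $G$, denote by $\lin G$ its linear span and by $G^\perp\subset V^*$ its annihilator. The \emph{rank} of $G$ is $\dim\lin G$. The set $\sH_G=\sH\cap G^\perp$ spans $G^\perp$.

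The image $C/G$ of $C$ in $V/\lin G$ is again a pointed cone with at most $N$ rays. Its facets are defined by $\sH_G$, and its faces are the images $F/G$ of the faces $F\supset G$.

We write $[k]=\{1,\ldots,k\}$. The notation $X\ll Y$ means $X\leq cY$ for a constant $c$ depending only on the dimension.

\begin{defn}\label{profile}
Let $G$ be a face of $C$ and let $b=\dim G^\perp$.

(1) The \emph{profile} of $G$ is the sequence $m_1(G)\geq\cdots\geq m_b(G)\geq1$ given by
$$m_i(G)=\min\{\,|\sH_G\setminus W|\;:\;W\subset G^\perp\hbox{ a subspace of dimension }i-1\,\}.$$

(2) For a function $\chi\colon[0,\infty)\to[0,1]$, put
$$\Phi_\chi(G)=\prod_{i=1}^bN^{\chi(\log_Nm_i(G))}.$$
\end{defn}

Read backwards, the profile is the sequence of generalized Hamming weights \cite{W} of the real linear code defined by $\sH_G$. If $G\subset F$, then $F/G$ has the same profile in $C/G$ as $F$ has in $C$.

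\begin{defn}
A subspace $U\subset V$ \emph{pierces} a nonzero face $F$ if $U+\lin F=V$ and $U\cap\lin F$ is a line which meets the relative interior of $F$.
\end{defn}

\subsection{The bounds}
For $0\leq\xi\leq1/4$, set
$$\gamma(\xi)=1-\frac{2(1-\xi)}{3+2\ln(1-\xi)}.$$
Then $\gamma(0)=1/3$ and $\gamma(1/4)=1-\frac{3}{6-4\ln(4/3)}=0.3813\ldots$.

\begin{thm}\label{main}
Let $P$ be a $d$-polytope with at most $N$ vertices and at most $N$ facets.

(1) Let $0\leq j\leq d-1$ and $0\leq\xi\leq1/4$ satisfy $\min(j+1,d-j)\leq2\xi(d+1)$. Then $P$ has $O_d(N^{\gamma(\xi)(d+1)})$ faces of dimension $j$.

(2) The total number of faces of $P$ is $O_d(N^{\gamma(1/4)(d+1)})$. In particular, $f(d,N)=O_d(N^{0.3814(d+1)})$.
\end{thm}

This improves the upper bound in (\ref{known}) for $d=6$ and for every $d\geq8$. For sections we prove a sharp estimate.

\begin{thm}\label{sections}
Let $P$ be a $d$-polytope with at most $N$ vertices and at most $M$ facets, where $N,M\geq2$, and let $L$ be an affine subspace. Then the number of vertices of $P\cap L$ is
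$$O_d\Big(\exp\frac{(d+1)\ln N\,\ln M}{2\ln N+\ln M}\Big).$$
For $M=N$ this is $O_d(N^{(d+1)/3})$.
\end{thm}

\begin{rem}
Example \ref{join} shows that Theorem \ref{sections} is optimal up to the constant when $N$ has order $M^k$ and $2k+1$ divides $d+1$. Whether the coefficient in part (2) of Theorem \ref{main} can be lowered to $1/3$ is left open.
\end{rem}

Section 2 compares profiles by means of a flag of subspaces of $V^*$. Section 3 bounds a weighted sum over the faces pierced by one subspace and derives Theorem \ref{sections}. Section 4 shows that a face becomes pierced, or vanishes, after contracting at most half of a basis of its rays, and derives Theorem \ref{main}. Section 5 contains examples.

\section{Profiles and flags of subspaces}
In $\S2.1$ we find a single flag which attains the whole profile of the zero face up to a constant factor. In $\S2.2$ we record the position of a face relative to this flag. In this section and the next, $n=\dim V\geq1$.

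\subsection{An adapted flag}

\begin{lem}\label{flag}
There is a complete flag $0=W_0\subset W_1\subset\cdots\subset W_n=V^*$ such that
$$|\sH\setminus W_{j-1}|\leq n^2m_j(0)\quad\hbox{for }1\leq j\leq n.$$
\end{lem}

\begin{proof}
For $i=1,\ldots,n$ in turn, choose $h_i$ uniformly at random from $\sH\setminus W_{i-1}$ and put $W_i=W_{i-1}+\R h_i$. This is possible because $\sH$ spans $V^*$.

Fix $j$, and fix a subspace $W$ of dimension $j-1$ with $|\sH\setminus W|=m_j(0)$. Suppose that the inequality fails for $j$. Then $W_{j-1}\neq W$, so there is some $i\leq j-1$ with
$$h_i\notin W\quad\hbox{and}\quad|\sH\setminus W_{i-1}|\geq|\sH\setminus W_{j-1}|>n^2m_j(0).$$
Given $h_1,\ldots,h_{i-1}$ with $|\sH\setminus W_{i-1}|>n^2m_j(0)$, the probability that $h_i\notin W$ is less than $1/n^2$. So the inequality for $j$ fails with probability at most $(j-1)/n^2$. The sum of these probabilities over $j$ is less than $1$.
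\end{proof}

Fix such a flag and put $M_j=|\sH\setminus W_{j-1}|$. Thus $M_1\geq\cdots\geq M_n\geq1$.

\subsection{The position of a face}

\begin{defn}
For a face $F$ with $\dim F^\perp=b$, let
$$J(F)=\{j\in[n]\;:\;W_j\cap F^\perp\neq W_{j-1}\cap F^\perp\}=\{j_1<\cdots<j_b\},$$
and put $M_{j_i}(F)=m_i(F)$ for $1\leq i\leq b$.
\end{defn}

\begin{lem}\label{position}
Let $F$ be a face, let $J=J(F)$ and let $0\leq k\leq n$. Put $W=W_k\cap F^\perp$.

(1) We have $M_j(F)\leq M_j$ for all $j\in J$.

(2) The space $W$ is the annihilator in $W_k$ of some $|[k]\setminus J|$ rays of $C$.

(3) There are at least $\frac1{n!}\prod_{j\in J\setminus[k]}M_j(F)$ tuples $(h_j)_{j\in J\setminus[k]}$ with $h_j\in\sH_F\setminus W_{j-1}$ which give a basis of $F^\perp/W$.
\end{lem}

\begin{proof}
(1) The space $W_{j_i-1}\cap F^\perp$ has dimension $i-1$. Hence $m_i(F)\leq|\sH_F\setminus W_{j_i-1}|\leq M_{j_i}$.

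(2) We have $\dim W=|J\cap[k]|$. So the image of $\lin F$ in $W_k^*$, which is the annihilator of $W$, has dimension $|[k]\setminus J|$. Take rays of $F$ whose images give a basis of it.

(3) Let $s=\dim W$. Pick elements of $\sH_F$ one after another, each outside the span of $W$ and the earlier ones. This produces at least
$$m_{s+1}(F)\cdots m_b(F)=\prod_{j\in J\setminus[k]}M_j(F)$$
ordered bases of $F^\perp/W$. Sort each of them according to the first member of the flag in which an element lies. If $j$ is the $i$-th smallest element of $J\setminus[k]$, then $(W_{j-1}\cap F^\perp)/W$ has dimension $i-1$. So at most $i-1$ elements of the basis lie in $W_{j-1}$, and the $i$-th element of the sorted basis does not. Each sorted basis arises at most $n!$ times.
\end{proof}

\section{Pierced faces}
In $\S3.1$ we prove a weighted form of the asymptotic Upper Bound Theorem. In $\S3.2$ we apply it once for each member of the flag and interpolate between the results. In $\S3.3$ we deduce two estimates in terms of $\Phi_\chi$, and Theorem \ref{sections}.

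\subsection{A weighted upper bound theorem}
The splitting used below comes from Seidel's proof \cite{S} of the asymptotic Upper Bound Theorem. The lemma says in particular that few vertices can lie on many independent tuples of facets. Estimates of that kind are usually obtained by the random sampling method of Clarkson and Shor \cite{CS}.

\begin{lem}\label{seidel}
Let $U\subset V$ be a subspace of dimension $e+1$, and let $S_1,\ldots,S_e\subset\sH$. For a ray $\rho$ of the cone $C\cap U$, let $\beta(\rho)$ be the number of tuples in $S_1\times\cdots\times S_e$ whose common kernel in $U$ is $\lin\rho$. Then
$$\sum_\rho\beta(\rho)^{1/2}\leq2^e\prod_{i=1}^e|S_i|^{1/2}.$$
\end{lem}

\begin{proof}
The form $\ell=\sum_{h\in\sH}h$ is positive on $C\setminus\{0\}$. Let $Q=\{x\in C\cap U:\ell(x)=1\}$, and let $u_\rho$ be the point of $Q$ on $\rho$. If $(h_1,\ldots,h_e)$ is counted by $\beta(\rho)$, then $\ell,h_1,\ldots,h_e$ restrict to a basis of $U^*$. Choose $y\in U^*$ with no zero coordinate in any of these finitely many bases. On $U$ we have
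$$y=y(u_\rho)\,\ell+\sum_{i=1}^ec_ih_i,\qquad c_i\neq0.$$
Call $I=\{i:c_i>0\}$ the type of the tuple.

Suppose that $x\in Q$ and $h_i(x)=0$ for all $i\in I$. Then $y(x)\leq y(u_\rho)$. Equality forces all $h_i(x)$ to vanish, and hence $x=u_\rho$. So $u_\rho$ is the unique maximizer of $y$ on $Q\cap\bigcap_{i\in I}\ker h_i$. In the same way, it is the unique minimizer of $y$ on $Q\cap\bigcap_{i\notin I}\ker h_i$. Thus, once $I$ is known, each of the subtuples $(h_i)_{i\in I}$ and $(h_i)_{i\notin I}$ determines $\rho$.

Let $\beta_I(\rho)$ be the number of tuples of type $I$ counted by $\beta(\rho)$. Let $p_I(\rho)$ and $q_I(\rho)$ be the numbers of their distinct subtuples of the first and the second kind. Then
$$\beta_I(\rho)\leq p_I(\rho)q_I(\rho),\qquad\sum_\rho p_I(\rho)\leq\prod_{i\in I}|S_i|,\qquad\sum_\rho q_I(\rho)\leq\prod_{i\notin I}|S_i|.$$
By the Cauchy--Schwarz inequality, $\sum_\rho\beta_I(\rho)^{1/2}\leq\prod_i|S_i|^{1/2}$. It remains to sum over $I$ and to use $\beta(\rho)^{1/2}\leq\sum_I\beta_I(\rho)^{1/2}$.
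\end{proof}

\subsection{Interpolation along the flag}
For a subspace $U\subset V$ and a set $J\subset[n]$, denote by $\sF(U,J)$ the set of faces $F$ which are pierced by $U$ and satisfy $J(F)=J$.

\begin{prop}\label{levels}
(1) For $0\leq k\leq n$, we have
$$\sum_{F\in\sF(U,J)}\;\prod_{j\in J\setminus[k]}\Big(\frac{M_j(F)}{M_j}\Big)^{1/2}\ll N^{|[k]\setminus J|}.$$

(2) For real numbers $1\geq w_1\geq\cdots\geq w_n\geq0$, we have
$$\sum_{F\in\sF(U,J)}\;\prod_{j\in J}\Big(\frac{M_j(F)}{M_j}\Big)^{(1-w_j)/2}\ll\prod_{j\notin J}N^{w_j}.$$
\end{prop}

\begin{proof}
(1) By part (2) of Lemma \ref{position}, the space $W_k\cap F^\perp$ takes at most $N^{|[k]\setminus J|}$ values on $\sF(U,J)$. Fix one value $W$. It suffices to show that the faces with this value contribute $\ll1$ to the sum.

Put $e=|J\setminus[k]|$, and let $U'$ be the common kernel of $W$ in $U$. Let $F$ be one of the faces in question. Since $U+\lin F=V$, the restriction map $F^\perp\to U^*$ is injective. Its image is the annihilator of the line $U\cap\lin F$. Hence $\dim U=|J|+1$ and $\dim U'=e+1$.

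The set $\rho_F=F\cap U=F\cap U'$ is a ray of $C\cap U'$. It meets the relative interior of $F$, so distinct faces give distinct rays. Apply Lemma \ref{seidel} to $U'$ and to the sets $\sH\setminus W_{j-1}$ for $j\in J\setminus[k]$. These sets have $M_j$ elements. A tuple which gives a basis of $F^\perp/W$ has common kernel $\lin{\rho_F}$ in $U'$. So by part (3) of Lemma \ref{position},
$$\beta(\rho_F)\geq\frac1{n!}\prod_{j\in J\setminus[k]}M_j(F).$$
The contribution of these faces is therefore at most $2^n\sqrt{n!}$.

(2) Put $w_0=1$, $w_{n+1}=0$ and $\theta_k=w_k-w_{k+1}$ for $0\leq k\leq n$. The $\theta_k$ are nonnegative and add up to $1$. Moreover,
$$\sum_{k<j}\theta_k=1-w_j\quad\hbox{and}\quad\sum_k\theta_k\,|[k]\setminus J|=\sum_{j\notin J}w_j.$$
Denote by $A_k(F)$ the summand in (1). Then the summand in (2) is $\prod_kA_k(F)^{\theta_k}$. H\"older's inequality gives
$$\sum_F\prod_kA_k(F)^{\theta_k}\leq\prod_k\Big(\sum_FA_k(F)\Big)^{\theta_k},$$
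and (2) follows from (1).
\end{proof}

\subsection{Two estimates and the proof of Theorem \ref{sections}}

\begin{prop}\label{pair}
Let $\chi,\eta\colon[0,\infty)\to[0,1]$. Suppose that $\chi$ is nondecreasing and $1$-Lipschitz, and that
\begin{equation}\label{cond}
\eta(t)+\tfrac12(1-\chi(s))(s-t)\leq\chi(s)\quad\hbox{for }0\leq t\leq s.
\end{equation}
Then for every subspace $U\subset V$,
$$\sum_{F\text{ pierced by }U}\Phi_\eta(F)\ll\Phi_\chi(0).$$
\end{prop}

\begin{proof}
Put $s_j=\log_NM_j$ and $w_j=\chi(s_j)$, so that $1\geq w_1\geq\cdots\geq w_n\geq0$. Let $F\in\sF(U,J)$ and $j\in J$. By part (1) of Lemma \ref{position}, we can apply (\ref{cond}) with $s=s_j$ and $t=\log_NM_j(F)$. Taking the product over $j\in J$, we get
$$\Phi_\eta(F)\leq\prod_{j\in J}N^{w_j}\Big(\frac{M_j(F)}{M_j}\Big)^{(1-w_j)/2}.$$
So part (2) of Proposition \ref{levels} gives
$$\sum_{F\in\sF(U,J)}\Phi_\eta(F)\ll\prod_{j=1}^nN^{w_j}.$$
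By Lemma \ref{flag} and the assumptions on $\chi$, we have $N^{w_j}\leq n^2N^{\chi(\log_Nm_j(0))}$. Hence the right hand side is $\ll\Phi_\chi(0)$. Finally, there are only $2^n$ sets $J$.
\end{proof}

From now on, let
$$\varphi(s)=\frac{s}{2+s}.$$
We call a function $\chi\colon[0,\infty)\to[0,1]$ \emph{admissible} if it is concave and continuously differentiable, with $0\leq\chi'\leq1$ and $\chi+2\chi'\geq1$.

\begin{cor}\label{two}
(1) For any face $G\neq C$, a subspace of $V/\lin G$ pierces $\ll\Phi_\varphi(G)$ faces of $C/G$.

(2) If $\chi$ is admissible, then $\sum_G\Phi_\chi(G)\ll\Phi_\chi(0)$, where $G$ runs over all faces of $C$.
\end{cor}

\begin{proof}
(1) We have $\frac12(1-\varphi(s))s=\varphi(s)$. So (\ref{cond}) holds for $\chi=\varphi$ and $\eta=0$. Apply Proposition \ref{pair} to the cone $C/G$.

(2) For $t\leq s$, concavity gives
$$\chi(s)-\chi(t)\geq\chi'(s)(s-t)\geq\tfrac12(1-\chi(s))(s-t).$$
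So (\ref{cond}) holds with $\eta=\chi$. Let $G\neq C$ be a face. Every ray of $C/G$ is pierced by the whole space $V/\lin G$. By Proposition \ref{pair} for $C/G$,
$$\sum_{\substack{F\supset G\\ \operatorname{rank}F=\operatorname{rank}G+1}}\Phi_\chi(F)\ll\Phi_\chi(G).$$
Every face of rank $a\geq1$ contains a face of rank $a-1$. Hence, by induction on $a$, the sum of $\Phi_\chi$ over the faces of rank $a$ is $\ll\Phi_\chi(0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sections}]
Let $C$ be the cone over $P$, so that $n=d+1$. Let $U$ be the linear span of $L\times\{1\}$. A vertex of $P\cap L$ lies in the relative interior of a unique face $F$ of $C$, and it spans $U\cap\lin F$. In particular, distinct vertices give distinct faces.

Consider the faces of a fixed rank $a$ obtained in this way. For all of them, $U+\lin F$ has dimension $\dim U+a-1$. If this is less than $n$, enlarge $U$ by a vector which lies in none of the spaces $U+\lin F$. The intersections $U\cap\lin F$ do not change. Repeating this, we reach a subspace which pierces all these faces. By part (1) of Corollary \ref{two}, their number is $\ll\Phi_\varphi(0)$. Since $m_i(0)\leq M$ for all $i$,
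$$\Phi_\varphi(0)\leq N^{n\varphi(\log_NM)}=\exp\frac{n\ln N\,\ln M}{2\ln N+\ln M}.$$
Summing over $a$ finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{main}}
In $\S4.1$ we reduce arbitrary faces to pierced faces of a small family of quotients. In $\S4.2$ we construct an admissible function which dominates a multiple of $\varphi$. In $\S4.3$ we combine these with the two parts of Corollary \ref{two}.

\subsection{Contracting half of a basis}

\begin{lem}\label{half}
Let $1\leq a\leq n$. Let $\sG_a$ be the set of faces which are the smallest face containing some set of at most $a/2$ rays of $C$. There is a subspace $U\subset V$ with the following property. Every face $F$ of rank $a$ contains a face $G\in\sG_a$ such that either $F=G$, or the image of $U$ in $V/\lin G$ pierces $F/G$.
\end{lem}

\begin{proof}
For each face $F$ of rank $a$, choose a basis of $\lin F$ consisting of generators of rays of $F$. Take a subspace $U$ of dimension $n-a+1$ which is complementary to the span of any $a-1$ vectors from any one of these bases. A generic subspace will do.

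Let $v_1,\ldots,v_a$ be the basis chosen for $F$. Then $U+\lin F=V$, and $U\cap\lin F$ is spanned by a vector $u=\sum_ic_iv_i$ with all $c_i\neq0$. After replacing $u$ by $-u$ if necessary, at most $a/2$ of the $c_i$ are negative. Let $G$ be the smallest face containing those $v_i$ for which $c_i<0$. Then $G\in\sG_a$ and $G\subset F$.

Suppose that $G\neq F$. The vector $\sum_i|c_i|v_i$ lies in the relative interior of $F$ and is congruent to $u$ modulo $\lin G$. So the image of $u$ lies in the relative interior of the nonzero pointed cone $F/G$, and in particular it is not zero. Since $\lin G\subset\lin F$, we have
$$(U+\lin G)\cap\lin F=\R u+\lin G.$$
Together with $U+\lin F=V$, this shows that the image of $U$ pierces $F/G$.
\end{proof}

\subsection{An admissible function}

\begin{lem}\label{function}
Let $0\leq\xi\leq1/4$. There are a number $\lambda\geq1$ and an admissible function $\chi$ such that
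$$\chi\geq\lambda\varphi\ \hbox{ on }[0,1]\qquad\hbox{and}\qquad\Big(1-\frac1\lambda\Big)\xi+\frac{\chi(1)}\lambda=\gamma(\xi).$$
\end{lem}

\begin{proof}
The function
$$g(s)=\varphi(s)+2\varphi'(s)=1-\frac{2s}{(2+s)^2}$$
decreases on $[0,1]$ from $1$ to $7/9$. Put $\sigma=1+2\ln(1-\xi)\in(0,1]$ and $\lambda=1/g(\sigma)\in[1,9/7]$. Then
\begin{equation}\label{match}
1-\lambda\varphi(\sigma)=2\lambda\varphi'(\sigma)>0.
\end{equation}
Define
$$\chi(s)=\begin{cases}\lambda\varphi(s)&\hbox{for }0\leq s\leq\sigma,\\ 1-(1-\lambda\varphi(\sigma))\,e^{-(s-\sigma)/2}&\hbox{for }s\geq\sigma.\end{cases}$$
Both pieces are increasing and concave. They have the same value at $\sigma$, and by (\ref{match}) also the same derivative. So $\chi$ is concave and continuously differentiable, takes values in $[0,1]$, and satisfies $0\leq\chi'\leq\lambda/2\leq1$. On $[0,\sigma]$ we have $\chi+2\chi'=\lambda g\geq1$. On $[\sigma,\infty)$ we have $\chi+2\chi'=1$. Hence $\chi$ is admissible.

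The function $\delta=\chi-\lambda\varphi$ vanishes on $[0,\sigma]$. On $[\sigma,1]$ it satisfies $\delta+2\delta'=1-\lambda g\geq0$, so that $e^{s/2}\delta(s)$ is nondecreasing there. Thus $\chi\geq\lambda\varphi$ on $[0,1]$.

Finally, $e^{-(1-\sigma)/2}=1-\xi$ gives $\chi(1)=\xi+\lambda(1-\xi)\varphi(\sigma)$. Therefore
$$\Big(1-\frac1\lambda\Big)\xi+\frac{\chi(1)}\lambda=\xi+(1-\xi)\varphi(\sigma)=1-\frac{2(1-\xi)}{2+\sigma}=\gamma(\xi).\qedhere$$
\end{proof}

\subsection{The count}

\begin{proof}[Proof of Theorem \ref{main}]
Since $\min(j+1,d-j)\leq(d+1)/2$ for every $j$, part (2) follows from part (1) with $\xi=1/4$. We prove part (1) in three steps. Let $n=d+1$.

\underline{Step (i).} Reduction to a sum over $\sG_a$.

Polarity preserves the hypothesis on $P$ and exchanges faces of dimension $j$ with faces of dimension $d-1-j$. So we may assume that $a=j+1$ satisfies $a\leq2\xi n$. Let $C$ be the cone over $P$, and let $f_j$ be the number of its faces of rank $a$. The set $\sG_a$ of Lemma \ref{half} satisfies
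\begin{equation}\label{few}
|\sG_a|\ll N^{a/2}\leq N^{\xi n}.
\end{equation}
By Lemma \ref{half} and part (1) of Corollary \ref{two}, and because $\Phi_\varphi\geq1$,
\begin{equation}\label{reduce}
f_j\ll\sum_{G\in\sG_a}\big(1+\Phi_\varphi(G)\big)\ll\sum_{G\in\sG_a}\Phi_\varphi(G).
\end{equation}

\underline{Step (ii).} A moment of $\Phi_\varphi$.

Take $\lambda$ and $\chi$ from Lemma \ref{function}. As $C$ has at most $N$ facets, all the numbers $\log_Nm_i(G)$ lie in $[0,1]$. So $\Phi_\varphi(G)^\lambda\leq\Phi_\chi(G)$ for every face $G$, and $\Phi_\chi(0)\leq N^{n\chi(1)}$. By part (2) of Corollary \ref{two},
\begin{equation}\label{moment}
\sum_{G\in\sG_a}\Phi_\varphi(G)^\lambda\ll N^{n\chi(1)}.
\end{equation}

\underline{Step (iii).} Conclusion.

Apply H\"older's inequality to (\ref{reduce}), and insert (\ref{few}) and (\ref{moment}). We obtain
$$f_j\ll|\sG_a|^{1-1/\lambda}\Big(\sum_{G\in\sG_a}\Phi_\varphi(G)^\lambda\Big)^{1/\lambda}\ll N^{n\left((1-1/\lambda)\xi+\chi(1)/\lambda\right)}=N^{n\gamma(\xi)},$$
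where the last equality is given by Lemma \ref{function}.
\end{proof}

\section{Examples}
The first example gives the lower bound in (\ref{known}) and the optimality of Theorem \ref{sections}. Its case $k=1$ is well known. The second shows why that theorem does not by itself bound all faces.

\begin{exam}\label{join}
Fix $k,t\geq1$ and let $m\geq3$. Let $Q$ be a product of $k$ polygons with $m$ sides each, and let $P$ be the join of $t$ copies of $Q$. Then $P$ has dimension $d=t(2k+1)-1$. It has $N=tm^k$ vertices and $M=tkm$ facets.

The cone over $P$ is the direct sum of $t$ copies of the cone over $Q$. Setting their $t$ height coordinates equal, we get a section of $P$ which is affinely isomorphic to $Q^t$. This section has $m^{kt}$ vertices. On the other hand, as $m\to\infty$,
$$\frac{(d+1)\ln N\,\ln M}{2\ln N+\ln M}=kt\ln m+O(1).$$
So the bound of Theorem \ref{sections} is attained up to a constant factor.

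For $k=1$, the polytope $P$ has $tm$ vertices, $tm$ facets and at least $m^t$ faces. Taking one or two pyramids over it covers the other residues of $d$ modulo $3$.
\end{exam}

\begin{exam}
Let $C$ be the cone over an $N$-gon. A subspace pierces at most two of its $N$ faces of rank $2$, since a line crosses at most two edges of a convex polygon in their relative interiors. So the faces of a given rank cannot always be pierced by a bounded number of subspaces. In Lemma \ref{half}, all but at most two of the edges require the contraction of one endpoint.
\end{exam}

\begin{thebibliography}{EKZ}

\bibitem[ABS]{ABS} D. Avis, D. Bremner and R. Seidel, \emph{How good are convex hull algorithms?}, Comput. Geom. 7 (1997), 265--301.

\bibitem[CS]{CS} K. L. Clarkson and P. W. Shor, \emph{Applications of random sampling in computational geometry, II}, Discrete Comput. Geom. 4 (1989), 387--421.

\bibitem[E]{E} J. Erickson, \emph{Faces of intricate polytopes}, open problem page, \texttt{https://jeffe.cs.illinois.edu/open/intricate.html}.

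\bibitem[EKZ]{EKZ} D. Eppstein, G. Kuperberg and G. M. Ziegler, \emph{Fat 4-polytopes and fatter 3-spheres}, in: Discrete Geometry, Dekker, 2003, 239--265.

\bibitem[ES]{ES} H. Edelsbrunner and M. Sharir, \emph{A hyperplane incidence problem with applications to counting distances}, in: Applied Geometry and Discrete Mathematics: The Victor Klee Festschrift, Amer. Math. Soc., 1991, 253--263.

\bibitem[M]{M} P. McMullen, \emph{The maximum numbers of faces of a convex polytope}, Mathematika 17 (1970), 179--184.

\bibitem[S]{S} R. Seidel, \emph{The upper bound theorem for polytopes: an easy proof of its asymptotic version}, Comput. Geom. 5 (1995), 115--116.

\bibitem[W]{W} V. K. Wei, \emph{Generalized Hamming weights for linear codes}, IEEE Trans. Inform. Theory 37 (1991), 1412--1418.

\end{thebibliography}

\end{document}
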